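\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{note}[theorem]{Note}
\newtheorem{question}[theorem]{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Y}{\mathbb{Y}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\inte}{int}

\begin{document}

\title{The complexity of homeomorphism relations on two-dimensional absolute retracts and plane curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the homeomorphism relation of all metrizable compacta is continuously reducible to that of two-dimensional absolute retracts in $\R^3$, and also to that of one-dimensional locally connected continua in the plane. Both relations are therefore Borel bireducible with the universal orbit equivalence relation, and none of the dimensions involved can be lowered. This strengthens a theorem of Krupski and Vejnar and determines the complexity of $n$-dimensional compacta for every $n\geq1$, answering a question of Dud\'ak and Vejnar. Ambient homeomorphism of compact subsets of the square and conjugacy of homeomorphisms of the square have the same complexity.
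\end{abstract}

Keywords: Borel reduction, universal orbit equivalence relation, absolute retract, Peano continuum, Lelek fan, Sierpi\'nski carpet.

Mathematics Subject Classification 03E15, 54H05 and 54F15.

\section{Introduction}

The difficulty of a classification problem can be described by locating it, with respect to \emph{Borel reducibility}, among some standard equivalence relations (see \cite{Gao}). Two of them matter for the classification of compact metrizable spaces:
\begin{itemize}
\item the isomorphism of countable graphs, which bounds the problems that are \emph{classifiable by countable structures},
\item the \emph{universal orbit equivalence relation}, which bounds all problems given by Borel actions of Polish groups.
\end{itemize}
By Hjorth's theory of turbulence \cite{Hjorth}, the second is strictly more complex than the first.

The first level is the exact complexity of the homeomorphism relation for zero-dimensional compacta \cite{CamerloGao}, compacta in the line \cite{ChangGaoDim}, dendrites \cite{CDM}, regular continua \cite{KV} and absolute retracts in the plane \cite{DV}. Zielinski \cite{Zielinski} showed that the class of all compacta is on the second level. His result was extended to continua by Chang and Gao \cite{ChangGao}, to locally connected continua by Cie\'sla \cite{Ciesla}, and to absolute retracts by Krupski and Vejnar \cite{KV}, who reduced compacta to absolute retracts continuously. Their absolute retracts contain the Hilbert cube, and they asked whether a Borel reduction can decrease the dimension.

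In bounded dimension only weaker lower bounds seem to have been known. Chang and Gao \cite{ChangGaoDim} proved that, for $n\geq 2$, compacta and continua in $[0,1]^n$ are not classifiable by countable structures, and that neither are compacta in $[0,1]^n$ up to ambient homeomorphism. Dud\'ak and Vejnar \cite{DV} proved the same for absolute retracts in $\R^3$ and for one-dimensional locally connected plane continua. They asked for the exact complexity of $n$-dimensional compacta, $n\geq1$.

We show that all these problems are on the second level. In Theorem~\ref{AR} we reduce compacta continuously to two-dimensional absolute retracts in $\R^3$. In Theorem~\ref{curves} we reduce them continuously to one-dimensional locally connected plane continua. The results on the first level quoted above show that both theorems are optimal in the dimension of the spaces and in the dimension of the ambient space. The remaining classes are covered by Corollary~\ref{classes}.

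The main step is Proposition~\ref{fan}. For an uncountable Polish group $G$ it gives a fan in a disc and a continuous map from a $G_\delta$ set of its end points onto $G$, such that every left translation of $G$ lifts to a homeomorphism of the disc. This is deduced from a uniqueness theorem for certain lacunary series in a Banach space (Theorem~\ref{unique}). For the zero Banach space that theorem is a variant of the uniqueness of the Lelek fan \cite{BO,Charatonik} and of hairy arcs \cite{AO}, and its proof is an approximate back and forth argument, related in spirit to the projective Fra\"iss\'e construction in \cite{BaKw}. Two further ideas are borrowed. Equivariant compactifications of a Polish group were used to code its orbits by Rosendal and Zielinski \cite{RZ}. Marking closed sets by discrete sets which accumulate on them, and telling the markers apart by simple $n$-ods, follows \cite{Zielinski,ChangGao,KV}.

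\section{Definitions and notations}

We write $\N=\{1,2,\dots\}$, $I=[0,1]$ and $Q=I^\N$. The space of nonempty compact subsets of $Z$ with the Hausdorff metric is $2^Z$. For compact $Z$, the Polish group of its homeomorphisms is $\mathcal H(Z)$. A \emph{Peano continuum} is a locally connected continuum, and absolute retracts are compact and metrizable. A family of sets is \emph{null} if for each $\varepsilon>0$ only finitely many of its members have diameter greater than $\varepsilon$. A \emph{simple $n$-od}, $n\geq3$, is a union of $n$ arcs which have one common end point, the \emph{vertex}, and are otherwise disjoint.

A \emph{reduction} of an equivalence relation $E$ on $X$ to an equivalence relation $E'$ on $X'$ is a map $\Phi\colon X\to X'$ such that $xEy\iff\Phi(x)E'\Phi(y)$. We speak of \emph{Borel} or \emph{continuous reducibility} according to the regularity of $\Phi$, and of \emph{bireducibility} if there are reductions in both directions. As in \cite{KV}, the name of a class of compacta also stands for the homeomorphism relation on it. The class of all compacta is coded by $2^Q$. The classes of absolute retracts, Peano continua and $n$-dimensional compacta are Borel; see \cite[Section~2]{DV}.

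We call a relation \emph{universal} if it is Borel bireducible with the universal orbit equivalence relation. Two standard facts will be used. First, every Borel action of a Polish group on a standard Borel space is Borel isomorphic to a continuous action on a Polish space \cite[Theorem~5.2.1]{BK}. Second, by the $Z$-set unknotting theorem \cite[Theorem~5.3.7]{vanMill}, the map $A\mapsto A\times\{0\}$ continuously reduces compacta to the orbit equivalence relation of the action of $\mathcal H(Q\times I)$ on $2^{Q\times I}$.

Let $D$ be the closed unit disc in $\R^2=\R^2\times\{0\}\subseteq\R^3$. A \emph{disc} is any homeomorphic copy of $D$ in the plane. Homeomorphisms of the members of a null family of pairwise disjoint discs, each fixing the boundary pointwise, combine with the identity to a homeomorphism of the plane. We use this freely, together with two consequences of the Schoenflies theorem.
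\begin{itemize}
\item[(S1)] Two orientation preserving embeddings of a disc into the interior of a disc $\Delta$ differ by a homeomorphism of $\Delta$ which fixes $\partial\Delta$ pointwise.
\item[(S2)] If simple $n$-ods $T\subseteq\Delta$ and $T'\subseteq\Delta'$ each meet the boundary of the respective disc exactly in one end point, then some orientation preserving homeomorphism $\Delta\to\Delta'$ maps $T$ onto $T'$.
\end{itemize}
The next two facts are needed only for Theorem~\ref{curves}. The first is Whyburn's theorem \cite{Whyburn}, with the homeomorphism extended over the holes. The second is a form of Moore's decomposition theorem; see \cite[Section~25]{Daverman}.

\begin{fact}\label{whyburn}
Let $\mathcal D$ be a null family of pairwise disjoint discs in the interior of a disc $\Delta$, with dense union. Removing their interiors from $\Delta$ leaves a one-dimensional Peano continuum without cut points. If $(\Delta',\mathcal D')$ is another such pair, then every homeomorphism $\partial\Delta\to\partial\Delta'$ extends to a homeomorphism $\Delta\to\Delta'$ which carries $\mathcal D$ onto $\mathcal D'$.
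\end{fact}

\begin{fact}\label{moore}
Let $\mathcal D$ be a null family of pairwise disjoint discs in a bounded open set $U\subseteq\R^2$. There is a continuous map $\pi\colon\R^2\to\R^2$ which is the identity outside $U$, maps $U$ onto $U$, and whose nondegenerate fibers are exactly the members of $\mathcal D$.
\end{fact}

\section{Main results}

We first prove the uniqueness theorem. Then we construct the fan, use it to code orbits, and obtain the reductions in Theorems~\ref{AR} and~\ref{curves}.

Let $\E$ be a separable real Banach space and let $\Y=\E\times\R$ with the norm $\|(z,t)\|=\|z\|+|t|$. We call $t$ the \emph{height} of $(z,t)$ and put $e=(0,1)$. The closed convex cone
\[P=\{(z,t)\in\Y\colon\|z\|\leq t\}\]
defines a partial order on $\Y$, in which $p\leq p'$ means $p'-p\in P$. Observe that
\begin{equation}\label{order}
\|p\|\leq\delta\ \Longrightarrow\ -\delta e\leq p\leq\delta e,
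\qquad\qquad
(z,t)\in P\ \Longrightarrow\ \|(z,t)\|\leq2t.
\end{equation}
We add to $\Y$ a greatest element $\infty$ of infinite height, with $\infty+p=\infty$. By \eqref{order}, a series of elements of $P$ converges if and only if the heights are summable. Otherwise we define its sum to be $\infty$.

A \emph{loop} is a continuous $1$-periodic map $\lambda\colon\R\to P$ with $\lambda(0)=0$. Loops form a separable space in the supremum metric.

\begin{definition}
A \emph{rich series} is a map $\gamma\colon\R\to\Y\cup\{\infty\}$ of the form
\[\gamma(\xi)=a+\sum_{k=1}^\infty\lambda_k(m_k\xi),\]
where $a\in\Y$, the $\lambda_k$ are loops, $m_k\in\N$, and
\begin{itemize}
\item[(R1)] every loop is a cluster point of the sequence $(\lambda_k)$,
\item[(R2)] $m_{k+1}$ is a multiple of $k!\,m_k$,
\item[(R3)] $\|\gamma_{k-1}(\xi)-\gamma_{k-1}(\zeta)\|<1/k$ whenever $|\xi-\zeta|\leq1/m_k$.
\end{itemize}
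Here $\gamma_k(\xi)=a+\sum_{j\leq k}\lambda_j(m_j\xi)$. We denote the height of $\gamma(\xi)$ by $N(\xi)$, and we write $\gamma(\xi)=(v(\xi),N(\xi))$ when it is finite.
\end{definition}

Rich series exist for every $a$: choose the loops first and then the numbers $m_k$ inductively, using uniform continuity. We have $\gamma_0\leq\gamma_1\leq\dots\leq\gamma$, and
\begin{equation}\label{grid}
\gamma(u)=\gamma_{k-1}(u)\quad\text{whenever } m_ku\in\Z.
\end{equation}
In particular, $\gamma$ is finite at every rational point.

\begin{lemma}\label{semi}
Let $\gamma$ be a rich series and let $\xi_l\to\xi$ in $\R$.
\begin{itemize}
\item[(a)] $N$ is lower semicontinuous and unbounded above on every open interval.
\item[(b)] If $\gamma(\xi_l)\to p\in\Y$, then $\gamma(\xi)\leq p$.
\item[(c)] If $\limsup_lN(\xi_l)\leq N(\xi)<\infty$, then $\gamma(\xi_l)\to\gamma(\xi)$.
\end{itemize}
\end{lemma}

\begin{proof}
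The function $N$ is the supremum of the continuous heights $N_k$ of the maps $\gamma_k$. By (R1), loops $\lambda_k$ reaching any prescribed height occur for arbitrarily large $k$. Since $m_k\to\infty$, this gives (a). For (b), pass to the limit in $\gamma_k(\xi_l)\leq\gamma(\xi_l)$, first in $l$ and then in $k$. For (c), note that $\|\gamma-\gamma_k\|\leq2(N-N_k)$ wherever $N$ is finite. Hence
\[\limsup_l\|\gamma(\xi_l)-\gamma(\xi)\|\leq4(N(\xi)-N_k(\xi))\]
for every $k$, and the right-hand side tends to zero.
\end{proof}

A pair of rational numbers $u<u^+$ is a \emph{$\delta$-step} for $\gamma$ if
\[u^+-u<\delta,\qquad\|\gamma(u^+)-\gamma(u)\|<\delta,\qquad\gamma\geq\gamma(u)-\delta e\ \text{ on }[u,u^+].\]
A \emph{$\delta$-chain} is a finite or two-sided infinite sequence in which any two consecutive terms form a $\delta$-step. Part (b) of the next lemma allows us to insert a prescribed excursion at any point of a chain.

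\begin{lemma}\label{chains}
Let $\gamma$ be a rich series, $u$ a rational number and $\delta>0$.
\begin{itemize}
\item[(a)] For every rational $u^+>u$ there is a $\delta$-chain from $u$ to $u^+$.
\item[(b)] Let $r\geq1$ and let $p_0,\dots,p_r\in\Y$ satisfy $p_0=p_r=\gamma(u)$, $p_i\geq\gamma(u)$ and $\|p_{i+1}-p_i\|<\delta$. For every $\eta>0$ there is a $\delta$-chain $u=w_0<\dots<w_r<u+\eta$ with $\|\gamma(w_i)-p_i\|<\eta$ for all $i$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Take $k$ with $m_ku,m_ku^+\in\Z$ and $1/k,1/m_k<\delta$. By (R3), \eqref{order}, \eqref{grid} and the inequality $\gamma\geq\gamma_{k-1}$, the multiples of $1/m_k$ in $[u,u^+]$ form a $\delta$-chain.

(b) Let $\lambda$ be the piecewise linear loop with $\lambda(i/r)=p_i-\gamma(u)$. Given $\theta>0$, by (R1) there are arbitrarily large $k\geq r$ with $m_ku\in\Z$ and $1/k+\sup\|\lambda_k-\lambda\|<\theta$. For such $k$, (R3) and \eqref{grid} give
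\[\|\gamma_k(\xi)-\gamma(u)-\lambda(m_k(\xi-u))\|<\theta\qquad\text{for }\xi\in[u,u+1/m_k].\]
Put $w_i=u+i/(rm_k)$. Then $m_{k+1}w_i\in\Z$ by (R2), so $\gamma(w_i)=\gamma_k(w_i)$, and this point is within $\theta$ of $p_i$. On $[w_i,w_{i+1}]$ we have $\gamma\geq\gamma_k$ and
\[\|\gamma_k(\xi)-\gamma(w_i)\|<\|p_{i+1}-p_i\|+2\theta.\]
It suffices to take $\theta$ small and $k$ large.
\end{proof}

Let $\gamma=(v,N)$ and $\gamma'=(v',N')$ be rich series in $\Y$. A \emph{$\delta$-matching} consists of a $\delta$-chain $(u_i)_{i\in\Z}$ for $\gamma$ and a $\delta$-chain $(u'_i)_{i\in\Z}$ for $\gamma'$ such that, for some $n\in\N$ and all $i$,
\[u_{i+n}=u_i+1,\qquad u'_{i+n}=u'_i+1,\qquad\|v(u_i)-v'(u'_i)\|<\delta.\]
The \emph{associated maps} $h,c\colon\R\to\R$ are affine on each $[u_i,u_{i+1}]$ and satisfy
\[h(u_i)=u'_i,\qquad c(u_i)=N'(u'_i)-N(u_i).\]
Thus $h$ is an increasing homeomorphism with $h(\xi+1)=h(\xi)+1$, and $c$ is $1$-periodic.

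\begin{lemma}\label{refine}
For every $\delta$-matching with associated maps $h,c$ there is a $\delta/2$-matching whose associated maps $\bar h,\bar c$ satisfy
\[|\bar h-h|\leq2\delta,\qquad|\bar h^{-1}-h^{-1}|\leq2\delta,\qquad|\bar c-c|\leq8\delta.\]
\end{lemma}

\begin{proof}
We refine both chains and then let each of them imitate, by excursions, the refinement of the other. All choices are made $n$-periodically in $i$.

Put $a_i=\gamma(u_i)$, $a'_i=\gamma'(u'_i)$ and $c_i=c(u_i)$. Then
\[\|a'_i-a_i-c_ie\|<\delta,\qquad|c_{i+1}-c_i|<2\delta.\]
Choose $\delta/4$-chains $C_i$ for $\gamma$ from $u_i$ to $u_{i+1}$ and $C'_i$ for $\gamma'$ from $u'_i$ to $u'_{i+1}$. Let $\alpha_i$ and $\alpha'_i$ be the sequences of values of $\gamma$ on $C_i$ and of $\gamma'$ on $C'_i$. Define
\[s_i=(3\delta-c_i)e,\qquad s'_i=(3\delta+c_i)e.\]
The terms of $\alpha'_i$ are $\geq a'_i-\delta e\geq a_i+(c_i-2\delta)e$. The terms of $\alpha_i$ are $\geq a_i-\delta e\geq a'_{i+1}-(c_i+3\delta)e$. Consequently,
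\begin{equation}\label{above}
\text{all terms of $\alpha'_i+s_i$ are $\geq a_i$,\quad and all terms of $\alpha_i+s'_i$ are $\geq a'_{i+1}$.}
\end{equation}

Let $\langle p,p'\rangle$ be the sequence from $p$ to $p'$ which divides the segment between them into $\ell$ equal parts. Here $\ell$ is fixed so large that the parts of all segments below are shorter than $\delta/4$. The \emph{$i$-th block} is the following pair of rows:
\[
\begin{array}{c|c|c|c}
1&2&3&4\\ \hline
\langle a_i,\ a'_i+s_i\rangle&\alpha'_i+s_i&\langle a'_{i+1}+s_i,\ a_i\rangle&\alpha_i\\[2pt]
\langle a_i+s'_{i-1},\ a'_i\rangle&\alpha'_i&\langle a'_{i+1},\ a_i+s'_i\rangle&\alpha_i+s'_i
\end{array}
\]
In either row each piece ends with the first term of the next piece, also when we pass from block $i$ to block $i+1$. We concatenate all the pieces, identifying these common terms. The two pieces in a column have the same length, so the terms of the two rows correspond to each other. In block $i$, the lower term minus the corresponding upper term is a convex combination of $s'_{i-1}$, $-s_i$ and $s'_i$. It is therefore of the form
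\begin{equation}\label{diff}
te\quad\text{with}\quad|t-c_i|\leq5\delta.
\end{equation}

Now we realize the rows by chains. Let $0<\eta<\delta/4$ be smaller than the length of every step of the chains $C_i$ and $C'_i$. Pieces 1, 2, 3 of the upper row of block $i$ form a sequence which starts and ends at $a_i$. By \eqref{above} and convexity, all its terms are $\geq a_i$. Lemma~\ref{chains}(b) realizes this sequence, with error less than $\eta$, by a $\delta/4$-chain in $[u_i,u_i+\eta)$ starting at $u_i$. Substitute this chain for the first point $u_i$ of $C_i$. Its last point and the second point of $C_i$ form a $(\delta/4+\eta)$-step. Doing this for all $i$, we get a $\delta/2$-chain for $\gamma$ whose values are within $\eta$ of the terms of the upper row.

In the lower row, pieces 3, 4 of block $i$ and piece 1 of block $i+1$ form a sequence which starts and ends at $a'_{i+1}$, and whose terms are $\geq a'_{i+1}$. We realize it in $[u'_{i+1},u'_{i+1}+\eta)$ and substitute the result for the first point of $C'_{i+1}$. This gives a $\delta/2$-chain for $\gamma'$ whose values are within $\eta$ of the terms of the lower row.

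By \eqref{diff} and $2\eta<\delta/2$, the two new chains form a $\delta/2$-matching. The points representing block $i$ lie in $[u_i,u_{i+1}]$ and in $[u'_i,u'_{i+2}]$, respectively. Hence $\bar h$ maps $[u_i,u_{i+1}]$ into $[u'_i,u'_{i+2}]$, which gives the first two estimates. On $[u_i,u_{i+1}]$ we have $|\bar c-c_i|\leq5\delta+2\eta<6\delta$ and $|c-c_i|<2\delta$, which gives the third.
\end{proof}

\begin{theorem}\label{unique}
For any two rich series $\gamma,\gamma'$ in $\Y$ there are an increasing homeomorphism $h$ of $\R$ with $h(\xi+1)=h(\xi)+1$ and a continuous $1$-periodic function $c\colon\R\to\R$ such that
\[\gamma'(h(\xi))=\gamma(\xi)+c(\xi)e\qquad\text{for every }\xi\in\R.\]
\end{theorem}

\begin{proof}
Since $\gamma\geq\gamma(0)$ and $\gamma'\geq\gamma'(0)$, the sequences $u_i=u'_i=i$ form a $\delta_0$-matching for a large enough $\delta_0$. Lemma~\ref{refine} yields $\delta_l$-matchings, $\delta_l=2^{-l}\delta_0$, for which $h_l$, $h_l^{-1}$ and $c_l$ converge uniformly. The limits of $h_l$ and $h_l^{-1}$ are mutually inverse. Put $h=\lim h_l$ and $c=\lim c_l$.

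Suppose that $\gamma(\xi)$ is finite. Let $\xi_l$ be the largest point of the $l$-th chain for $\gamma$ with $\xi_l\leq\xi$. Then $\xi_l\to\xi$ and $\gamma(\xi_l)\leq\gamma(\xi)+\delta_le$. So $\gamma(\xi_l)\to\gamma(\xi)$ by Lemma~\ref{semi}(c). Moreover, $h_l(\xi_l)\to h(\xi)$ and
\[\|\gamma'(h_l(\xi_l))-\gamma(\xi_l)-c_l(\xi_l)e\|<\delta_l.\]
Lemma~\ref{semi}(b) now gives $\gamma'(h(\xi))\leq\gamma(\xi)+c(\xi)e$. This inequality is trivial if $\gamma(\xi)=\infty$. The same argument, applied to the chains for $\gamma'$, the point $h(\xi)$ and the maps $h_l^{-1}$, gives $\gamma(\xi)\leq\gamma'(h(\xi))-c(\xi)e$.
\end{proof}

By a \emph{radius} we mean a segment from $0$ to a point of $\partial D$. Let $L\subseteq D$ be compact and star-shaped with respect to $0$. A \emph{tip} of $L$ is a point different from $0$ which is the outermost point of $L$ on its radius.

\begin{proposition}\label{fan}
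Let $G$ be an uncountable Polish group. There are a nowhere dense compact set $L\subseteq\inte D$, star-shaped with respect to $0$, a nonempty $G_\delta$ set $W$ of tips of $L$ without isolated points, and a continuous map $q\colon W\to G$ with the following property. For every $g\in G$ there is an orientation preserving $f_g\in\mathcal H(D)$ which maps radii onto radii and satisfies
\[f_g(L)=L,\qquad f_g(W)=W,\qquad q(f_g(w))=g\,q(w)\ \text{ for }w\in W.\]
\end{proposition}

\begin{proof}
Let $d$ be a bounded compatible left-invariant metric on $G$. Let $\iota(g)=d(g,\cdot)$ be the isometric embedding of $G$ into $\ell_\infty(G)$, and let $\E$ be the closed linear span of $\iota(G)$. Left translations act on the separable space $\E$ by linear isometries, and $g\cdot\iota(g')=\iota(gg')$. Being completely metrizable, $\iota(G)$ is a $G_\delta$ subset of $\E$. Fix a rich series $\gamma=(v,N)$ with $a=(\iota(1_G),0)$.

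Identify the cylinder $(\R/\Z)\times\R$ with $\inte D\setminus\{0\}$ by the map
\[(\xi,t)\mapsto(1+2^t)^{-1}(\cos2\pi\xi,\sin2\pi\xi),\]
and put $L=\{0\}\cup\{(\xi,t)\colon t\geq N(\xi)\}$. By $N\geq0$ and Lemma~\ref{semi}(a), this is a compact nowhere dense star-shaped subset of $\inte D$. Its tips form the set $\Gamma=\{(\xi,N(\xi))\colon N(\xi)<\infty\}$. This set is $G_\delta$, because it is obtained from the closed set $\{t\geq N(\xi)\}$ by removing the closed sets $\{t\geq N(\xi)+1/k\}$. By Lemma~\ref{semi}(c), the map $(\xi,N(\xi))\mapsto v(\xi)$ is continuous on $\Gamma$. Hence
\[W_0=\{(\xi,N(\xi))\in\Gamma\colon v(\xi)\in\iota(G)\}\]
is $G_\delta$, and $q(\xi,N(\xi))=\iota^{-1}(v(\xi))$ is continuous on $W_0$. The set $W_0$ contains the tip with $\xi=0$.

Let $g\in G$. The map $(z,t)\mapsto(g\cdot z,t)$ is a linear isometry of $\Y$ which maps $P$ onto $P$. Composing $\gamma$ with it therefore gives another rich series. By Theorem~\ref{unique} there are $h$ and $c$ such that
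\[N(h(\xi))=N(\xi)+c(\xi),\qquad v(h(\xi))=g\cdot v(\xi),\]
the latter whenever $N(\xi)<\infty$. The map $f_g(\xi,t)=(h(\xi),t+c(\xi))$ extends to an orientation preserving homeomorphism of $D$. It maps radii onto radii, preserves $L$ and $W_0$, and satisfies $q\circ f_g=g\,q$ on $W_0$.

In particular $q(W_0)=G$, so $W_0$ is uncountable. Let $W$ be the perfect kernel of the Polish space $W_0$. It is nonempty, closed in $W_0$ and preserved by every $f_g$.
\end{proof}

Fix $G,L,W,q$ and the maps $f_g$ as in Proposition~\ref{fan}, and put
\[K=\overline W,\qquad O=\inte D\setminus L.\]
The open set $O$ is dense in $D$ and meets each radius in an interval. Every nonempty relatively open subset of $W$ is uncountable.

\begin{definition}
Let $(V_n)_{n\in\N}$ be a sequence of relatively open subsets of $W$. A \emph{marking} of $(V_n)$ is a countable set $M\subseteq O$, each point of which is given a \emph{type} in $\N$, such that
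\begin{itemize}
\item each $p\in M$ lies on the radius of a point $w(p)\in W$, and different points of $M$ lie on different radii,
\item the segments $\sigma_p$ from $p$ to $w(p)$ form a null family,
\item for each $n$, the points $w(p)$ with $p$ of type $n$ form a dense subset of $V_n$.
\end{itemize}
\end{definition}

The next lemma is an ambient version of the back and forth argument of \cite[Proposition~1]{Zielinski}.

\begin{lemma}\label{marking}
If $M$ and $M'$ are markings of the same sequence $(V_n)$, then some homeomorphism of $D$ which is the identity outside $O$ maps $M$ onto $M'$ and preserves types.
\end{lemma}

\begin{proof}
Nonempty open subsets of $W$ are uncountable, so there is a third marking of $(V_n)$ which avoids all radii used by $M$ and $M'$. We may thus assume that $M$ and $M'$ use no common radius. Then the segments $\sigma_p$, $p\in M\cup M'$, are pairwise disjoint. They form a null family and each of them meets $L$, so they are locally finite in $O$.

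We construct pairwise disjoint arcs in $O$. Each will join some $p\in M$ to some $p'\in M'$ of the same type and will meet no segment other than $\sigma_p$ and $\sigma_{p'}$. Enumerate $M$ and $M'$, and take the first unused point alternately from the two sets. Suppose that it is $p\in M$; the other case is symmetric. The finitely many arcs constructed so far miss $\sigma_p$.

Choose a short arc $\beta\subseteq O$ with midpoint $p$ on the circle centered at $0$, such that $\beta$ misses all segments other than $\sigma_p$. Since $W$ has no isolated points, there is a sequence of distinct unused points $p'\in M'$, of the same type as $p$, with $w(p')\to w(p)$. Along this sequence $p'\to w(p)$ as well. Eventually the radius of $p'$ meets $\beta$. Join $p$ to $p'$ by going along $\beta$ to this radius and then along the radius. This arc lies in $O$ and meets no segment other than $\sigma_p$ and $\sigma_{p'}$. As $p'\to w(p)$, these arcs converge to $\sigma_p$ in the Hausdorff metric. Hence we can choose one which misses the previous arcs and has diameter less than $2\diam\sigma_p$.

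In the end all points of $M\cup M'$ are paired. The arcs form a null family, and so they too are locally finite in $O$. Enclose them in the interiors of pairwise disjoint discs in $O$ which form a null family. In each disc move $p$ to $p'$, keeping the boundary fixed.
\end{proof}

Now let $G$ act continuously on a Polish space $X$. Fix a compatible metric and an open base $\{U_n\colon n\in\N\}$ of $X$. For $x\in X$ consider the relatively open sets
\[V_n(x)=\{w\in W\colon q(w)^{-1}\cdot x\in U_n\},\]
which cover $W$. The following objects are chosen independently of $x$:
\begin{itemize}
\item distinct points $w_j\in W$ and types $n_j\in\N$, for $j\in\N$, such that $\{w_j\colon n_j=n\}$ is dense in $W$ for every $n$,
\item points $p_j\in O$ on the radii of the points $w_j$, with $|p_j-w_j|<2^{-j}$,
\item numbers $0<\rho_j<2^{-j}$ such that the closed round discs $B_j^+$ with centers $p_j$ and radii $2\rho_j$ are pairwise disjoint and contained in $O$.
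\end{itemize}
The last choice is possible because the points $p_j$ do not accumulate in $O$. Let $B_j$ be the closed round disc with center $p_j$ and radius $\rho_j$. Define
\[r_j(x)=\min\bigl\{\tfrac12,\ \dist\bigl(q(w_j)^{-1}\cdot x,\,X\setminus U_{n_j}\bigr)\bigr\},\qquad J(x)=\{j\colon r_j(x)>0\},\]
where the distance to the empty set is infinite. The functions $r_j$ are continuous, and $j\in J(x)$ if and only if $w_j\in V_{n_j}(x)$. Therefore $M(x)=\{p_j\colon j\in J(x)\}$, with the types $n_j$, is a marking of $(V_n(x))$.

\begin{proposition}\label{coding}
Let $x,y\in X$.
\begin{itemize}
\item[(a)] If $x$ and $y$ lie in the same orbit, then there is a type preserving bijection $\tau\colon J(x)\to J(y)$ with the following property. Any orientation preserving homeomorphisms $\varphi_j\colon B_j\to B_{\tau(j)}$, $j\in J(x)$, have a common extension $F\in\mathcal H(D)$ with $F(L)=L$.
\item[(b)] For $z\in\{x,y\}$ and $j\in J(z)$ let $b_j(z)\in\R^3$ satisfy $|b_j(z)-p_j|\leq\rho_j$, and put
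\[S_n(z)=\{b_j(z)\colon j\in J(z),\ n_j=n\}.\]
If a homeomorphism $H$ between two compact subsets of $\R^3$ maps $S_n(x)$ onto $S_n(y)$ for every $n$, then $x$ and $y$ lie in the same orbit.
\end{itemize}
\end{proposition}

\begin{proof}
(a) Let $y=g\cdot x$. For $w\in W$ we have $q(f_g(w))^{-1}\cdot y=q(w)^{-1}\cdot x$, so $f_g(V_n(x))=V_n(y)$. Hence $f_g(M(x))$ is a marking of $(V_n(y))$. Composing $f_g$ with a homeomorphism from Lemma~\ref{marking}, we get an orientation preserving $F_0\in\mathcal H(D)$ and a type preserving bijection $\tau$ such that $F_0(L)=L$ and $F_0(p_j)=p_{\tau(j)}$ for $j\in J(x)$.

Precompose $F_0$ with a homeomorphism supported in the discs $B_j^+$ which shrinks each $B_j$ sufficiently towards its center. The resulting map $F_1$ satisfies $F_1(B_j)\subseteq B_{\tau(j)}$ for $j\in J(x)$. By (S1), there is a homeomorphism of $B^+_{\tau(j)}$, fixed on the boundary, whose composition with $F_1|B_j$ is $\varphi_j$. Following $F_1$ by all these homeomorphisms gives $F$.

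(b) The points $b_j(z)$ are distinct, $|b_j(z)-w_j|\to0$, and $W$ has no isolated points. Hence the set of accumulation points of $S_n(z)$ is $\overline{V_n(z)}$, and that of $\bigcup_nS_n(z)$ is $K$. It follows that $H(K)=K$ and $H(\overline{V_n(x)})=\overline{V_n(y)}$ for all $n$.

Both $W$ and $H^{-1}(W)$ are dense $G_\delta$ subsets of $K$. By the Baire theorem there is $w\in W$ with $w'=H(w)\in W$. Whenever $q(w)^{-1}\cdot x\in U_n$, we have $w'\in W\cap\overline{V_n(y)}$, and so $q(w')^{-1}\cdot y\in\overline{U_n}$ by continuity. Since the sets $U_n$ form a base, $q(w)^{-1}\cdot x=q(w')^{-1}\cdot y$.
\end{proof}

\begin{theorem}\label{AR}
The orbit equivalence relation of any continuous action of a Polish group on a Polish space is continuously reducible to two-dimensional absolute retracts in $\R^3$. In particular, compacta are continuously bireducible with two-dimensional absolute retracts in $\R^3$.
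\end{theorem}

\begin{proof}
We may assume that the group $G$ is uncountable, since otherwise we let $G\times\R$ act through its first factor. So we can use the notation introduced above. Let $T_n$ be a polygonal simple $(n+2)$-od in the unit ball of $\R^3$ which meets $\R^2$ only in the origin and has the origin as an end point. Define
\[\Phi(x)=D\cup\bigcup_{j\in\N}\bigl(p_j+\rho_jr_j(x)T_{n_j}\bigr).\]
This is the disc $D$ with a null family of pairwise disjoint trees attached at the points of $M(x)$. The map $\Phi$ is continuous, because the functions $r_j$ are continuous and $\rho_j\to0$.

The compactum $\Phi(x)$ is two-dimensional. Contracting all but finitely many trees to their roots deforms it, along arbitrarily small tracks, into a contractible subpolyhedron. A compactum which admits such deformations into absolute retracts contained in it is an absolute retract \cite[1.1 and 1.3]{Krasinkiewicz}. Hence $\Phi(x)$ is an absolute retract.

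If $x$ and $y$ lie in the same orbit, apply Proposition~\ref{coding}(a) with similarities $\varphi_j$. The resulting $F$ maps $p_j$ to $p_{\tau(j)}$, and the trees attached at these two points are similar. Extend $F$ over the trees by these similarities. The trees form null families, so the extension is a homeomorphism of $\Phi(x)$ onto $\Phi(y)$.

Conversely, for $j\in J(x)$ let $b_j(x)$ be the vertex of the $j$-th tree. Its complement in $\Phi(x)$ has exactly $n_j+2$ components. The complement of any point which is not such a vertex has at most two components. The same holds for $y$. Thus a homeomorphism $\Phi(x)\to\Phi(y)$ maps $S_n(x)$ onto $S_n(y)$ for all $n$, and Proposition~\ref{coding}(b) applies.

The last assertion follows by taking the action of $\mathcal H(Q\times I)$ on $2^{Q\times I}$. The reduction in the opposite direction comes from an embedding of $\R^3$ into $Q$.
\end{proof}

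To get one-dimensional spaces we replace the disc by a Sierpi\'nski carpet. This requires a version of Whyburn's theorem for open sets.

\begin{lemma}\label{carpet}
Let $U\subseteq\R^2$ be bounded and open. Let each of $\mathcal D$ and $\mathcal D'$ be a null family of pairwise disjoint discs in $U$ whose union is dense in $U$. Then some homeomorphism of the plane which is the identity outside $U$ carries $\mathcal D$ onto $\mathcal D'$.
\end{lemma}

\begin{proof}
Take $\pi$ and $\pi'$ from Fact~\ref{moore}. The set $\pi(\bigcup\mathcal D)\cup\pi'(\bigcup\mathcal D')$ is countable. After translating the coordinate system, it misses the boundaries of all dyadic squares. Take a Whitney decomposition of $U$, that is, a locally finite cover of $U$ by non-overlapping closed dyadic squares $R\subseteq U$ with $\diam R\leq\dist(R,\R^2\setminus U)$.

For each $R$, the set $\pi^{-1}(\partial R)$ is a simple closed curve which $\pi$ maps homeomorphically onto $\partial R$. It bounds the disc $\pi^{-1}(R)$. The members of $\mathcal D$ meeting this disc lie in its interior and have dense union in it. The same is true for $\pi'$. By Fact~\ref{whyburn}, the map $(\pi')^{-1}\circ\pi$ on $\pi^{-1}(\partial R)$ extends to a homeomorphism $\pi^{-1}(R)\to(\pi')^{-1}(R)$ which respects the two families. These extensions form a homeomorphism $H$ of $U$. Let $H$ be the identity outside $U$.

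It remains to check continuity at a point $z\notin U$. Let $z_l\in U$ and $z_l\to z$. Then $\pi(z_l)\to z$. The points $\pi(z_l)$ and $\pi'(H(z_l))$ lie in a common square whose diameter tends to zero, so $\pi'(H(z_l))\to z$. Since $(\pi')^{-1}(z)=\{z\}$, compactness gives $H(z_l)\to z$.
\end{proof}

\begin{theorem}\label{curves}
For every continuous action of a Polish group on a Polish space $X$ there is a continuous map $\Psi\colon X\to2^D$, whose values are one-dimensional Peano continua, such that the following are equivalent for $x,y\in X$:
\begin{itemize}
\item[(i)] $x$ and $y$ lie in the same orbit,
\item[(ii)] a homeomorphism of $D$ maps $\Psi(x)$ onto $\Psi(y)$,
\item[(iii)] $\Psi(x)$ and $\Psi(y)$ are homeomorphic.
\end{itemize}
In particular, compacta are continuously bireducible with one-dimensional Peano continua in the plane.
\end{theorem}

\begin{proof}
Again we may assume that $G$ is uncountable. The discs $B_j$ are locally finite in $O$. So we can add further discs, one at a time, to get a null family $\mathcal B$ of pairwise disjoint discs in $O$ which contains every $B_j$ and has dense union in $O$, hence in $D$. Let $\Sigma$ be $D$ with the interiors of the members of $\mathcal B$ removed.

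In each $B_j$ fix a polygonal simple $(n_j+2)$-od which meets $\partial B_j$ exactly in one of its end points, say $z_j$. Let $A_j(x)\subseteq B_j$ be its image under the homothety with center $z_j$ and ratio $r_j(x)$. Define
\[\Psi(x)=\Sigma\cup\bigcup_{j\in\N}A_j(x).\]
The map $\Psi$ is continuous. By Fact~\ref{whyburn}, $\Sigma$ is a one-dimensional Peano continuum, and so is the space $\Psi(x)$, which arises by attaching a null family of disjoint trees.

Assume (i), and take $\tau$ from Proposition~\ref{coding}(a). By (S2) we can choose the maps $\varphi_j$ so that $\varphi_j(A_j(x))=A_{\tau(j)}(y)$. Let $F$ be their common extension. Put
\begin{gather*}
U=O\setminus\bigcup_{k\in J(y)}B_k,\\
\mathcal D=\{F(B)\colon B\in\mathcal B\setminus\{B_j\colon j\in J(x)\}\},\qquad
\mathcal D'=\mathcal B\setminus\{B_k\colon k\in J(y)\}.
\end{gather*}
Since $F(O)=O$, these satisfy the assumptions of Lemma~\ref{carpet}. If $H$ is the resulting homeomorphism, then $H\circ F$ is a homeomorphism of $D$ which maps $\Psi(x)$ onto $\Psi(y)$. This proves (ii).

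Clearly (ii) implies (iii). Since $\Sigma$ has no cut points, the points whose complement in $\Psi(x)$ has exactly $n+2$ components, $n\in\N$, are the vertices of the trees $A_j(x)$ with $j\in J(x)$ and $n_j=n$. Hence (iii) implies (i) by Proposition~\ref{coding}(b). The last assertion follows as in Theorem~\ref{AR}.
\end{proof}

\begin{corollary}\label{classes}
The following relations are universal:
\begin{itemize}
\item[(a)] homeomorphism of two-dimensional absolute retracts in $\R^3$, and of one-dimensional Peano continua in $\R^2$,
\item[(b)] homeomorphism of $n$-dimensional compacta, for every $n\geq1$,
\item[(c)] homeomorphism of compacta in $I^n$, homeomorphism of continua in $I^n$, and ambient homeomorphism of compacta in $I^n$, for every $n\geq2$.
\end{itemize}
\end{corollary}

\begin{proof}
By the two facts on actions recalled in Section~2, each of these relations is reducible to an orbit equivalence relation, and for the lower bounds it is enough to reduce continuous actions. Part (a) follows from Theorems~\ref{AR} and~\ref{curves}. For (b), use the disjoint union of $\Psi(x)$ and $I^n$. For (c), identify $D$ with $I^2$ and use $\Psi(x)\times\{0\}^{n-2}$. A homeomorphism of $I^2$ extends to $I^n$ by taking its product with the identity.
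\end{proof}

\section{Auxiliary results and questions}

We record the sharpness of the main theorems and give two more applications of the construction.

\begin{note}
Absolute retracts of dimension at most one are dendrites. These are classifiable by countable structures \cite{CDM}, and so are absolute retracts in the plane \cite{DV}. Hence neither the dimension two nor the space $\R^3$ can be improved in Theorem~\ref{AR}. In the same way, the results on zero-dimensional compacta \cite{CamerloGao} and on compacta in the line \cite{ChangGaoDim} show that Theorem~\ref{curves} and the ranges of $n$ in Corollary~\ref{classes} are optimal.
\end{note}

\begin{note}
Krupski and Vejnar \cite{KV} asked whether compacta of dimension at most $n$ are continuously bireducible with $LC^{n-1}$, $C^{n-1}$ continua of dimension at most $n$. The answer is positive for all $n\geq1$, even with the class of all compacta in place of the former class. For $n=1$ this is Theorem~\ref{curves}, and for $n\geq2$ it follows from Theorem~\ref{AR}. The two theorems also answer their question about reductions which decrease the dimension.
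\end{note}

Hjorth \cite[Chapter~4]{Hjorth} proved that homeomorphisms of the interval are classifiable up to conjugacy by countable structures, whereas homeomorphisms of the square are not. We can determine the exact complexity in the latter case.

\begin{proposition}
The conjugacy relation on $\mathcal H(I^2)$ is universal.
\end{proposition}

\begin{proof}
Conjugacy is an orbit equivalence relation, so only the lower bound is needed. We work in $D$ and keep the notation of Section~3. Let $\theta_n\in\mathcal H(D)$ rotate the circle of radius $s$ by the angle $\frac{2\pi}{n+1}\min\{1,2-2s\}$. For $j\in J(x)$ let $B_j(x)$ be the round disc with center $p_j$ and radius $\rho_jr_j(x)\leq\rho_j/2$. Let $\Theta(x)\in\mathcal H(D)$ be the copy of $\theta_{n_j}$, rescaled and translated, on each $B_j(x)$, and the identity elsewhere. The map $\Theta$ is continuous.

If $x$ and $y$ lie in the same orbit, apply Proposition~\ref{coding}(a) with maps $\varphi_j$ which send $B_j(x)$ onto $B_{\tau(j)}(y)$ by a dilation and a translation. Then $F\circ\Theta(x)=\Theta(y)\circ F$.

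Conversely, the isolated fixed points of $\Theta(x)$ are exactly the points $p_j$, $j\in J(x)$. All other points sufficiently close to such a $p_j$ have least period $n_j+1$. A conjugacy between $\Theta(x)$ and $\Theta(y)$ therefore maps $M(x)$ onto $M(y)$ and preserves types. Now apply Proposition~\ref{coding}(b) with $b_j=p_j$.
\end{proof}

\begin{proposition}
Every Polish group is a topological quotient of a closed subgroup of $\mathcal H(I^2)$.
\end{proposition}

\begin{proof}
It is enough to treat an uncountable group $G$. Let $\widetilde G$ consist of those $f\in\mathcal H(D)$ with $f(K)=K$ for which there is $g\in G$ such that $q(f(w))=g\,q(w)$ for comeager many $w\in K$. This is a subgroup, and $f\mapsto g$ is a well defined homomorphism onto $G$ by Proposition~\ref{fan}.

Suppose that $f_l\in\widetilde G$ correspond to $g_l$ and that $f_l\to f$ in $\mathcal H(D)$. Then $f(K)=K$. For comeager many $w\in K$, the points $w$, $f(w)$ and all $f_l(w)$ lie in $W$, and
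\[g_l=q(f_l(w))\,q(w)^{-1}\longrightarrow q(f(w))\,q(w)^{-1}.\]
The limit thus does not depend on $w$. Hence $\widetilde G$ is closed and the homomorphism is continuous. It is open by the open mapping theorem for Polish groups.
\end{proof}

Our spaces contain a disc or a Sierpi\'nski carpet, so they are not rim-finite. The construction does not settle the following question from \cite{KV}.

\begin{question}
Is the homeomorphism relation of rim-finite compacta universal?
\end{question}

\begin{thebibliography}{99}

\bibitem{AO} J. M. Aarts and L. G. Oversteegen, \emph{The geometry of Julia sets}, Trans. Amer. Math. Soc. 338 (1993), 897--918.

\bibitem{BaKw} D. Barto\v sov\'a and A. Kwiatkowska, \emph{Lelek fan from a projective Fra\"iss\'e limit}, Fund. Math. 231 (2015), 57--79.

\bibitem{BK} H. Becker and A. S. Kechris, \emph{The descriptive set theory of Polish group actions}, Cambridge University Press, 1996.

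\bibitem{BO} W. D. Bula and L. G. Oversteegen, \emph{A characterization of smooth Cantor bouquets}, Proc. Amer. Math. Soc. 108 (1990), 529--534.

\bibitem{CDM} R. Camerlo, U. B. Darji and A. Marcone, \emph{Classification problems in continuum theory}, Trans. Amer. Math. Soc. 357 (2005), 4301--4328.

\bibitem{CamerloGao} R. Camerlo and S. Gao, \emph{The completeness of the isomorphism relation for countable Boolean algebras}, Trans. Amer. Math. Soc. 353 (2001), 491--518.

\bibitem{ChangGao} C. Chang and S. Gao, \emph{The complexity of the classification problem of continua}, Proc. Amer. Math. Soc. 145 (2017), 1329--1342.

\bibitem{ChangGaoDim} C. Chang and S. Gao, \emph{The complexity of the classification problems of finite-dimensional continua}, arXiv:1904.09634.

\bibitem{Charatonik} W. J. Charatonik, \emph{The Lelek fan is unique}, Houston J. Math. 15 (1989), 27--34.

\bibitem{Ciesla} T. Cie\'sla, \emph{Completeness of the homeomorphism relation of locally connected continua}, preprint.

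\bibitem{Daverman} R. J. Daverman, \emph{Decompositions of manifolds}, Academic Press, 1986.

\bibitem{DV} J. Dud\'ak and B. Vejnar, \emph{The complexity of homeomorphism relations on some classes of compacta with bounded topological dimension}, arXiv:2012.07327.

\bibitem{Gao} S. Gao, \emph{Invariant descriptive set theory}, CRC Press, 2009.

\bibitem{Hjorth} G. Hjorth, \emph{Classification and orbit equivalence relations}, American Mathematical Society, 2000.

\bibitem{Krasinkiewicz} J. Krasinkiewicz, \emph{On a method of constructing ANR-sets. An application of inverse limits}, Fund. Math. 92 (1976), 95--112.

\bibitem{KV} P. Krupski and B. Vejnar, \emph{The complexity of homeomorphism relations on some classes of compacta}, J. Symb. Log. 85 (2020); arXiv:1808.08760.

\bibitem{vanMill} J. van Mill, \emph{The infinite-dimensional topology of function spaces}, North-Holland, 2001.

\bibitem{RZ} C. Rosendal and J. Zielinski, \emph{Compact metrizable structures and classification problems}, J. Symb. Log. 83 (2018); arXiv:1610.00370.

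\bibitem{Whyburn} G. T. Whyburn, \emph{Topological characterization of the Sierpi\'nski curve}, Fund. Math. 45 (1958), 320--324.

\bibitem{Zielinski} J. Zielinski, \emph{The complexity of the homeomorphism relation between compact metric spaces}, Adv. Math. 291 (2016), 635--645.

\end{thebibliography}

\end{document}
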